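\documentclass[a4paper]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notn}{Notation}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\roi}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Vol}{Vol}
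\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{The $p$-adic zeta function of a hyperbolic 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Reidemeister torsions of a closed hyperbolic 3-manifold, with coefficients in the symmetric powers $\Sym^k$ of its holonomy, are algebraic numbers. They give special values of Ruelle zeta functions, and M\"uller showed that their growth in $k$ determines the volume. We decide when they can be interpolated $p$-adically in $k$, at a prime of degree one where the holonomy is trivial modulo $2p$. A non-zero interpolation exists if and only if the fundamental group has the pro-$p$ congruence subgroup property. In that case we obtain a $p$-adic meromorphic function with a functional equation, and we prove a class number formula for it: there is a double pole at $k=0$, whose leading coefficient is, up to sign, the order of the first homology group divided by the $p$-adic volume.
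\end{abstract}

\section*{Introduction}

The special values of Ruelle zeta functions behave in many ways like those of Dedekind zeta functions. Let $M$ be a closed oriented hyperbolic 3-manifold, with holonomy $\rho:\pi_1(M)\to\SL_2(\mathbb{C})$. For $k\geq1$ the local system $\Sym^k\rho$ is acyclic, so it has a Reidemeister torsion $\tau_k$, which lies in the trace field of $\rho$. Extending a theorem of David Fried \cite{Fri86}, Artur Wotzke \cite{Wot08} showed that the twisted Ruelle zeta function has absolute value $|\tau_k|^{\pm2}$ at the origin, the exponent being a matter of convention. Werner M\"uller \cite{Mul12} deduced that
\[
\lim_{k\to\infty}\frac{\log|\tau_k|}{k^2}=\frac{\Vol(M)}{4\pi}.
\]
For suitable arithmetic $M$, Simon Marshall and M\"uller \cite{MM13} expressed these special values through orders of cohomology groups, in analogy with Lichtenbaum's conjectures.

The values of the Riemann zeta function at negative integers also satisfy Kummer's congruences, and these lead to the $p$-adic zeta function of Kubota and Leopoldt. This paper treats the corresponding problem for $M$. \emph{Are the numbers $\tau_k$ the values of a $p$-adic analytic function of $k$, and if so, what does this function know about $M$?}

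We work in the following setting. Let $M$ be any closed connected oriented 3-manifold, put $\Gamma=\pi_1(M)$, and let $E/\Qp$ be a finite extension with ring of integers $\roi$ and residue field $\F$. Take a representation
\[
\rho:\Gamma\longrightarrow\SL_2(\roi),\qquad \rho\equiv1 \pmod{2p}.
\]
The closure $G$ of its image is a $p$-adic Lie group, and we suppose that $\Lie(G)$ is a $\Qp$-form of $\mathfrak{sl}_2(E)$. For a hyperbolic manifold, every prime of the trace field with completion $\Qp$ at which the traces are integral gives such a representation on a congruence cover. We call $\rho$ \emph{regular} if the map from the pro-$p$ completion $\widehat\Gamma$ onto $G$ is an isomorphism. This is the pro-$p$ congruence subgroup property of Nigel Boston and Jordan Ellenberg \cite{BE06}.

Attached to $\rho$ is a \emph{$p$-adic volume} $\Vol_p(M)\in E$, the $p$-adic Borel regulator of the fundamental class. Let $\X=\Z/m\Z\times\Zp$, where $m=|\F^\times|$, and for $\kappa\in\X$ write $s$ for its component in $\Zp$. The positive integers are dense in $\X$. Our main result is the following (see Theorem \ref{main}).

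\begin{introthm}
Suppose that $\rho$ is regular. Then there is a unique meromorphic function $\zeta_p(M,\kappa)$ on $\X$ with $\zeta_p(M,k)=\tau_k$ for all $k\geq1$. It has double poles where $s=0$, double zeros where $s=-2$, and no other zeros or poles. It satisfies
\[
\zeta_p(M,\kappa)\,\zeta_p(M,-2-\kappa)=1
\qquad\text{and}\qquad
\lim_{\kappa\to0}s^2\zeta_p(M,\kappa)=\pm\frac{|H_1(M,\Z)|}{\Vol_p(M)}.
\]
\end{introthm}

The sign depends only on the choices of orientation. For a hyperbolic manifold, then, one sequence of algebraic numbers gives the hyperbolic volume as $k\to\infty$ in $\mathbb{R}$, and the $p$-adic volume as $k\to0$ in $\X$. For arithmetic manifolds defined over an imaginary quadratic field, the second limit computes a Kubota--Leopoldt $L$-value at $2$ (Corollary \ref{arith}).

Regularity is also necessary. In Theorem \ref{valuations} we prove:

\begin{introthm}
Suppose that $\rho$ is not regular. Then for every $k\geq1$ such that $\Sym^k\rho$ is acyclic,
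\[
v_p(\tau_k)\geq k+1+2v_p\Big(\frac{k+2}{k}\Big).
\]
\end{introthm}

In the hyperbolic case it follows that $\tau_k\to0$ $p$-adically, so that a continuous function interpolating the $\tau_k$ on an open subset of $\X$ must vanish there. Theorems 1 and 2 therefore settle the interpolation problem in our setting. When the kernel of $\widehat\Gamma\to G$ has no quotient isomorphic to $\Zp$, the interpolation survives after an explicit exponential factor is removed (Theorem \ref{formula}). We prove nothing at primes of higher degree, and we do not know how often a given manifold is regular as the prime varies.

The proof of Theorem 1 takes place over the $p$-adic completion $R$ of the enveloping algebra of $\mathfrak{sl}_2$, which acts on all the symmetric powers at once. We show that over $R[1/p]$ the cellular chain complex of $M$ is homotopy equivalent to the Chevalley--Eilenberg complex. The torsion of the latter on $\Sym^k$ is $(k+2)^2/k^2$, and this accounts for the poles and zeros. The two complexes differ by a single class in $K_1(R[1/p])$, whose determinants on $\Sym^k$ vary analytically with $k$. The determinant is still defined at $k=0$, where neither complex is acyclic, and there it gives the class number formula.

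\medskip
\noindent\textbf{Comparison with earlier work:} The closest result is due to Burt Totaro \cite{Tot99}, who computed Euler characteristics of $p$-adic Lie groups by reducing to Lie algebras. In the regular case his work gives the \emph{valuation} of $\tau_k$. We use it in Section \ref{secval}, and Section \ref{seclie} refines his calculation for $\mathfrak{sl}_2$ to an exact identity. The interpolation of the numbers $\tau_k$ themselves, the criterion for it and the class number formula appear to be new. Christopher Deninger \cite{Den20} and Steffen Kionke \cite{Kio20} studied $p$-adic limits of torsion along towers of covers, with fixed coefficients. The first regular examples come from the work of Frank Calegari and Nathan Dunfield \cite{CD06} together with \cite{BE06}, and Calegari and Matthew Emerton \cite{CE11} related regularity to the growth of mod $p$ homology in such towers. The $p$-adic Borel regulator is due to Annette Huber and Guido Kings \cite{HK11}, and Yi Liu \cite{Liu21} applied it to 3-manifolds. Letting the exponent of a symmetric power vary $p$-adically goes back to Dwork (see \cite{Wan99}). Completed enveloping algebras were developed in \cite{AW13}, and Weibo Fu \cite{Fu24} used them to bound the cohomology of Bianchi groups as the weight grows.

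\section{Torsion and Volume}

This section defines the two invariants that we wish to compare, and introduces the ring over which we compare them.

\begin{notn}
Throughout, $p$ is any prime and $E/\Qp$ is a finite extension, with ring of integers $\roi$, uniformiser $\varpi$ and residue field $\F$. The valuation $v$ is normalised by $v(p)=1$, and the length $\ell$ of a finite $\roi$-module by $\ell(\roi/a)=v(a)$. Let $\g=\mathfrak{sl}_2(\roi)$, with the usual basis satisfying $[h,e]=2e$, $[h,f]=-2f$ and $[e,f]=h$. Put $T_k=\Sym^k\roi^2$ and $V_k=T_k\otimes E$.

We fix a closed connected oriented 3-manifold $M$ with a finite cell structure, and a representation $\rho$ of $\Gamma=\pi_1(M)$ in
\[
\mathcal{G}=\{g\in\SL_2(\roi):g\equiv1\bmod 2p\}.
\]
Let $G$ be the closure of $\rho(\Gamma)$, a torsion-free pro-$p$ Lie group over $\Qp$. \emph{We always assume that $\Lie(G)\otimes_{\Qp}E\to\mathfrak{sl}_2(E)$ is an isomorphism.} Let $N$ be the kernel of the surjection $\widehat\Gamma\to G$ from the pro-$p$ completion.
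\end{notn}

\begin{defn}
We say that $\rho$ is \emph{regular} if $N=1$, and \emph{weakly regular} if every continuous homomorphism $N\to\Qp$ is zero.
\end{defn}

\subsection{Reidemeister Torsion}

Let $Y$ be a bounded acyclic complex of finite-dimensional $E$-vector spaces, with ordered bases of its even and odd parts. Its \emph{torsion} is
\[
\tau(Y)=\det(d+\sigma:Y_\ev\to Y_\odd),
\]
where $\sigma$ is any chain contraction. We use the following standard properties (see \cite{Mil66}).
\begin{itemize}
\item[(T1)] The torsion does not depend on $\sigma$, and it is multiplicative in short exact sequences of acyclic complexes with compatible bases. The shifted complex, with differential $-d$, has torsion $(-1)^{\dim Y_\odd}\tau(Y)^{-1}$.
\item[(T2)] If the bases span a subcomplex $Y^\circ$ of $\roi$-modules, then $v(\tau(Y))=\sum_i(-1)^{i+1}\ell(H_i(Y^\circ))$.
\end{itemize}
We regard the cellular chains $C_*(\widetilde M)$ of the universal cover as a complex of free right $\Z[\Gamma]$-modules. To give it a basis, we order, orient and lift the cells of $M$.

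\begin{defn}
If $H_*(M,V_k)=0$, put $\tau_k=\tau(C_*(\widetilde M)\otimes_{\Z[\Gamma]}V_k)$, using the same basis of $V_k$ on each cell.
\end{defn}

The lifts do not matter, since $\Gamma$ acts on $V_k$ with determinant $1$. Changing the order or the orientations of the cells multiplies every $\tau_k$ by $\varepsilon^{k+1}$, for a single sign $\varepsilon$.

\subsection{The Completed Enveloping Algebra}

\begin{defn}
Let $R$ be the $\varpi$-adic completion of the enveloping algebra $U(\g)$, and put $R_E=R[1/p]$.
\end{defn}

The monomials $e^ah^bf^c$ form a topological $\roi$-basis of $R$. The ring $R/\varpi=U(\g\otimes\F)$ is Noetherian of finite global dimension, so the same is true of $R$ and $R_E$ (see \cite[7.3.7]{MR01}), and finitely generated $R$-modules are $\varpi$-adically complete. Each $T_k$ is a left $R$-module. The action on $T_0$ is the augmentation $R\to\roi$.

For $g\in\mathcal{G}$ we have $\log g\in2p\g$, so the series $\widetilde g=\exp(\log g)$ converges in $1+2pR$. By the Campbell--Hausdorff formula, $g\mapsto\widetilde g$ is a continuous homomorphism $\mathcal{G}\to R^\times$. Moreover $\widetilde g$ acts on $T_k$ as $g$ does. Composing with $\rho$ gives a ring homomorphism $\Z[\Gamma]\to R$.

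\begin{defn}
Define two complexes of finite free right $R$-modules as follows.
\begin{itemize}
\item[(i)] Let $C=C_*(\widetilde M)\otimes_{\Z[\Gamma]}R$.
\item[(ii)] Let $K=\bigwedge^*\g\otimes_\roi R$ be the Chevalley--Eilenberg complex, with differential
\begin{align*}
d(x\otimes r)&=xr,\\
d(x\wedge y\otimes r)&=y\otimes xr-x\otimes yr+[x,y]\otimes r,\\
d(h\wedge e\wedge f\otimes r)&=e\wedge f\otimes hr-h\wedge f\otimes er+h\wedge e\otimes fr.
\end{align*}
\end{itemize}
We write $C_E$ and $K_E$ for the complexes obtained by inverting $p$.
\end{defn}

The augmented complex $K\to\roi$ consists of complete torsion-free $\roi$-modules, and its reduction modulo $\varpi$ is the Chevalley--Eilenberg resolution of $\F$. Hence \emph{$K$ is a resolution of $\roi$}.

\subsection{The $p$-adic Volume}

The complex $C$ is free and is also augmented to $\roi$. There is therefore a chain map
\[
\phi:C\longrightarrow K
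\]
compatible with the augmentations, and it is unique up to homotopy. Tensoring with $T_0$ gives a chain map $\phi_0:C_*(M,\roi)\to\bigwedge^*\g$.

\begin{defn}
The \emph{$p$-adic volume} $\Vol_p(M)\in\roi$ is defined by $\phi_0([M])=\Vol_p(M)\,h\wedge e\wedge f$.
\end{defn}

The $p$-adic Borel regulator of \cite{HK11} is the locally analytic class in degree three that corresponds, under Lazard's isomorphism, to the Lie algebra cocycle $\eta(x,y,z)=\frac12\tr(x[y,z])$. It is shown there that this isomorphism is given by differentiating cochains at the identity and antisymmetrising. The next lemma justifies our terminology, and is otherwise needed only in Corollary \ref{arith}.

\begin{lem}\label{borel}
Up to sign, $\Vol_p(M)$ is the value of the $p$-adic Borel regulator on $\rho_*[M]$.
\end{lem}

\begin{proof}
Let $B_n=R^{\widehat\otimes n}\widehat\otimes R$ be the completed bar resolution of $\roi$. Both $B$ and $K$ are resolutions by topologically free $R$-modules which split over $\roi$. So the antisymmetrisation map $K\to B$ has a continuous homotopy inverse $\beta$. Composing $\beta$ in degree three with $\eta$ and the augmentation gives a continuous trilinear form on $R$. Its values at $(\widetilde g_1,\widetilde g_2,\widetilde g_3)$ define an analytic 3-cocycle on $\mathcal{G}$ whose antisymmetrised derivative is $\pm\eta$. This cocycle thus represents the regulator, up to sign. We may take $\phi$ to be the composite of $\beta$ with a chain map from $C_*(\widetilde M)$ to the bar resolution of $\Gamma$. As $\eta(h,e,f)=1$, the lemma follows.
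\end{proof}

\section{The Torsion of $\mathfrak{sl}_2$}\label{seclie}

We now compute the torsion of $K\otimes_RV_k=\bigwedge^*\g\otimes V_k$. We order the bases of the even and odd parts of $\bigwedge^*\g$ as
\[
(1,\ e\wedge f,\ h\wedge e,\ h\wedge f)\qquad\text{and}\qquad(h,\ h\wedge e\wedge f,\ e,\ f).
\]

\begin{prop}\label{lie}
For $k\geq1$, the complex $K\otimes_RV_k$ is acyclic, and its torsion is $(k+2)^2/k^2$.
\end{prop}

\begin{proof}
Put $L=\bigwedge^*\langle e,f\rangle\otimes V_k$, so that the complex is $L\oplus(h\wedge L)$. The isomorphism $\iota$ from the even part to the odd part that matches the two bases is given by $w\mapsto h\wedge w$ for $w\in L_\ev$, and by $h\wedge w\mapsto w$ for $w\in L_\odd$. The torsion is the determinant of the endomorphism $\iota^{-1}(d+\sigma)$. Both $d$ and $\iota$ preserve the weight spaces for the diagonal action of $h$, so we may treat one weight $\mu$ at a time.

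Suppose that $\mu\neq0$. In weight $\mu$ we have $d(h\wedge w)+h\wedge dw=\mu w$, so $\sigma(w)=\mu^{-1}h\wedge w$ is a contraction. For $w\in L$ write $dw=\partial w+h\wedge\beta w$, with $\partial w,\beta w\in L$. Then $d(h\wedge w)=\mu w-h\wedge\partial w$, and $d^2=0$ gives $\partial^2=-\mu\beta$. On $L_\ev\oplus(h\wedge L_\odd)$ we obtain
\[
\iota^{-1}(d+\sigma)=\begin{pmatrix}\beta+\mu^{-1}&-\partial\\ \partial&\mu\end{pmatrix}.
\]
The Schur complement of the lower right block is $\beta+\mu^{-1}+\mu^{-1}\partial^2=\mu^{-1}$. The determinant is therefore
\[
\mu^{\,n(\mu-2)+n(\mu+2)-2n(\mu)},
\]
where $n(\mu)$ is the multiplicity of the weight $\mu$ in $V_k$. The exponent is $1$ for $\mu=\pm(k+2)$, is $-1$ for $\mu=\pm k$, and is $0$ otherwise. So the non-zero weights contribute $(k+2)^2/k^2$.

The weight $0$ occurs only for even $k$. Take a non-zero $a\in V_k$ of weight $0$. Then $efa=fea=\lambda a$, where $\lambda=k(k+2)/4\neq0$. The weight $0$ subcomplex has a basis consisting of $a$ and
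\begin{gather*}
b=h\otimes a,\qquad x=e\otimes fa,\qquad y=f\otimes ea,\\
c=e\wedge f\otimes a,\qquad X=h\wedge x,\qquad Y=h\wedge y,\qquad z=h\wedge c.
\end{gather*}
The differential is
\[
db=0,\qquad dx=dy=\lambda a,\qquad dc=y-x+b,\qquad dX=dY=-\lambda b,\qquad dz=X-Y.
\]
A contraction is given by
\[
\sigma a=x/\lambda,\qquad\sigma b=-X/\lambda,\qquad\sigma y=c+X/\lambda,\qquad\sigma Y=-z,
\]
with $\sigma=0$ on the other basis vectors. Then $\iota^{-1}(d+\sigma)$ sends $a\mapsto X/\lambda$ and $X\mapsto-\lambda a$. Modulo $\langle a,X\rangle$, it sends $c\mapsto Y$ and $Y\mapsto-c$. Its determinant is $1$.
\end{proof}

\section{An Interpolation Theorem}

This section does not involve the manifold. We show that the determinants of any invertible matrix over $R_E$ on the modules $V_k$ can be interpolated.

\begin{thm}\label{interp}
Let $\xi\in\GL_n(R_E)$, and let $\det_k(\xi)$ be its determinant on $V_k^n$. There is a locally analytic function $D:\Zp\to1+\varpi\roi$, with $D(0)=1$ and $D(s)D(-2-s)=1$, such that
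\[
\det\nolimits_k(\xi)=\det\nolimits_0(\xi)^{k+1}D(k)\qquad\text{for all }k\geq0.
\]
\end{thm}

We first treat traces, and then matrices congruent to the identity. The general case follows from a calculation of $K_1(R_E)$.

\begin{lem}\label{traces}
For $r\in R$, the function $k\mapsto\tr(r|V_k)$ extends to a function $s\mapsto\tr_s(r)$ on $\Zp$ with the following properties.
\begin{itemize}
\item[(i)] For $0\leq a<p$, the function $t\mapsto\tr_{a+pt}(r)$ is given by a power series in $\roi\langle t\rangle$.
\item[(ii)] We have $\tr_{-2-s}(r)=-\tr_s(r)$.
\end{itemize}
\end{lem}

\begin{proof}
It is enough to treat a monomial $r$ in $e,h,f$, since $\roi\langle t\rangle$ is complete. In the monomial basis $u_0,\dots,u_k$ of $V_k$,
\[
hu_j=(k-2j)u_j,\qquad eu_j=ju_{j-1},\qquad fu_j=(k-j)u_{j+1}.
\]
So $\tr(r|V_k)=\sum_{j=0}^kP(j,k)$ for some polynomial $P$ with integer coefficients, and this sum is a polynomial in $k$. For $k=a+pt$ it equals
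\[
\sum_{j=0}^aP(j,a+pt)+\sum_{0\leq j<pt}P(j+a+1,a+pt).
\]
In terms of Bernoulli numbers, we have
\[
\sum_{0\leq j<pt}j^n=\sum_{i=1}^{n+1}\binom{n}{i-1}B_{n+1-i}\frac{p^i}{i}\,t^i.
\]
This lies in $\Zp[t]$, because $v(B_j)\geq-1$ and $v(p^i/i)\geq1$. Part (i) follows.

For (ii), recall that $U(\g_E)$ is the direct sum of its centre and $[\g_E,U(\g_E)]$. The centre is generated by a Casimir element acting on $V_k$ as $k(k+2)$. Hence $\tr(r|V_k)$ is $k+1$ times a polynomial in $k(k+2)$, and such a function changes sign under $k\mapsto-2-k$.
\end{proof}

We extend $\tr_s$ to matrices over $R$ by summing over the diagonal.

\begin{lem}\label{dets}
For $x\in M_n(R)$, the function $k\mapsto\det_k(1+\varpi x)$ extends to a locally analytic function $\Delta:\Zp\to1+\varpi\roi$ with $\Delta(s)\Delta(-2-s)=1$.
\end{lem}

\begin{proof}
Define continuous functions $c_i$ on $\Zp$ by the formal identity
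\[
\sum_{i\geq0}c_i(s)T^i=\exp\Big(\sum_{j\geq1}(-1)^{j-1}\tr_s(x^j)\frac{T^j}{j}\Big).
\]
At an integer $s=k\geq0$ this series is $\det_k(1+Tx)$, which has coefficients in $\roi$. By density, each $c_i$ takes values in $\roi$. Thus $\Delta(s)=\sum c_i(s)\varpi^i$ is a continuous extension with values in $1+\varpi\roi$. By Lemma \ref{traces}(ii), the formal series at $s$ and at $-2-s$ are inverse to one another, which gives the functional equation.

The identity $\log\Delta(s)=\sum_j(-1)^{j-1}\tr_s(x^j)\varpi^j/j$ holds at the non-negative integers, and hence everywhere. Its right-hand side is analytic on each coset of $p\Zp$, by Lemma \ref{traces}(i). A continuous function with locally analytic logarithm is locally analytic.
\end{proof}

\begin{lem}\label{kone}
Every class in $K_1(R_E)$ is the product of the class of a scalar $b\in E^\times$ and the class of a matrix $1+\varpi x$, where $x$ has entries in $R$.
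\end{lem}

\begin{proof}
Quillen proved that $K_i(\F)\to K_i(U(\g\otimes\F))$ is an isomorphism for all $i$ \cite[\S6, Theorem 7]{Qui73}. The rings $R$, $R_E$ and $R/\varpi$ are Noetherian and regular, so his localisation and d\'evissage theorems \cite[\S5]{Qui73} give an exact sequence
\[
K_1(R)\longrightarrow K_1(R_E)\longrightarrow K_0(R/\varpi)=\Z.
\]
The scalar $\varpi$ maps to a generator of $\Z$. It therefore suffices to treat the class of a matrix $\xi\in\GL_n(R)$. Since $K_1(R/\varpi)=\F^\times$, after increasing $n$ the reduction of $\xi$ is a product of elementary matrices and a diagonal matrix with entries in $\F^\times$. Lifting these factors to matrices of the same kind over $R$ and $\roi$, and dividing by them, leaves a matrix congruent to $1$ modulo $\varpi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{interp}]
Each $\det_k$ is a homomorphism $K_1(R_E)\to E^\times$, and it sends a scalar $b$ to $b^{k+1}$. By Lemmas \ref{dets} and \ref{kone}, we have $\det_k(\xi)=b^{k+1}\Delta(k)$ for all $k\geq0$. Take $D(s)=\Delta(s)\Delta(0)^{-s-1}$.
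\end{proof}

\section{A Comparison Theorem}

We return to the manifold, and prove that weak regularity makes its chain complex a resolution.

\begin{thm}\label{comparison}
If $\rho$ is weakly regular, then $\phi:C_E\to K_E$ is a homotopy equivalence.
\end{thm}

Both complexes are bounded and free, so it is enough to show that $C_E$ is a resolution of $E$. This depends only on the homotopy type of $M$, so in this section we may assume that there is a single $0$-cell.

Let $J\subset\Z[\Gamma]$ and $I\subset R_E$ be the augmentation ideals. As $K_E$ is a resolution, $I$ is the cokernel of $K_{E,2}\to K_{E,1}$. The cokernel of $C_{E,2}\to C_{E,1}$ is
\[
Q=J\otimes_{\Z[\Gamma]}R_E,
\]
and the differential induces a map $d:Q\to I$. The module $Q$ is generated by the elements $z(\gamma)=(\gamma-1)\otimes1$, which satisfy the cocycle relation $z(\gamma\delta)=z(\gamma)\delta+z(\delta)$. The image $Q^\circ$ of $J\otimes R$ in $Q$ is finitely generated over $R$, and hence complete. It is thus the unit ball for a Banach norm on $Q$.

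Let $\Gamma$ act on the right of the Banach space $W=E\oplus Q$ by
\[
(t,q)\gamma=(t,\ tz(\gamma)+q\gamma).
\]

\begin{claim}\label{factors}
This action comes from an action of $G$ that is continuous for the operator norm.
\end{claim}

\begin{proof}
The lattice $W^\circ=\roi\oplus Q^\circ$ is stable, and $\Gamma$ acts trivially on $Q^\circ/\varpi$ and on $W^\circ/Q^\circ$. So $W^\circ/\varpi^n$ has a finite filtration whose graded pieces are $\F$-vector spaces with trivial action. The image of $\Gamma$ in its automorphism group is therefore nilpotent and of $p$-power exponent. Being finitely generated, it is a finite $p$-group. Hence the action extends to $\widehat\Gamma$, continuously for the operator norm.

The subgroup $N$ acts trivially on $Q$, so the restriction of $z$ to $N$ is a continuous homomorphism $N\to Q$. Continuous $\Qp$-linear forms separate the points of $Q$, so this homomorphism vanishes by weak regularity.
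\end{proof}

From now on we regard $z$ as a cocycle on $G$.

\begin{claim}\label{lowdegree}
The map $d:Q\to I$ is an isomorphism. Thus $H_0(C_E)=E$ and $H_1(C_E)=0$.
\end{claim}

\begin{proof}
A continuous homomorphism between Banach--Lie groups over $\Qp$ is analytic \cite[Ch.~III, \S8, Theorem 1]{Bou72}. We may therefore differentiate the action of Claim \ref{factors}. An element $X\in\Lie(G)$ acts by $(t,q)X=(0,\,t\dot z(X)+qX)$, where $\dot z:\Lie(G)\to Q$ is $\Qp$-linear and
\[
\dot z([X,Y])=\dot z(X)Y-\dot z(Y)X.
\]
Since $\Lie(G)\otimes E=\g_E$, we can extend $\dot z$ linearly to $\g_E$. The displayed relation says that the map $X\otimes r\mapsto\dot z(X)r$ kills the image of $K_{E,2}$. It thus induces an $R_E$-linear map $j:I\to Q$ with $j(X)=\dot z(X)$. Differentiating $dz(g)=\widetilde g-1$ gives $d\dot z(X)=X$, so $d\circ j$ is the identity.

It remains to show that $j$ is surjective. Consider the cocycle $y(g)=z(g)-j(\widetilde g-1)$. For small $X\in\Lie(G)$ we have
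\[
z(\exp X)=\sum_{n\geq1}\frac{\dot z(X)X^{n-1}}{n!}=j(\exp X-1),
\]
so $y$ vanishes on an open normal subgroup $G'$. By the cocycle relation, the values of $y$ are fixed by $G'$. They are then killed by $\Lie(G)$, hence by $I$, and so they are fixed by $G$. Thus $y$ is a homomorphism from the finite group $G/G'$ to $Q$, and must be zero. So the image of $j$ contains the generators $z(\gamma)$ of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
We must show that $H_{3-i}(C_E)=0$ for $i=0,1$. The antipode $X\mapsto-X$ extends to an anti-automorphism of $R_E$ that sends $\widetilde g$ to $\widetilde g^{-1}$. Using it to exchange left and right modules, Poincar\'e duality on $M$ gives
\[
H_{3-i}(C_E)\cong H^i(\Hom_{R_E}(C_E,R_E)).
\]
For $i\leq1$, Claim \ref{lowdegree} identifies the right-hand side with $\mathrm{Ext}^i_{R_E}(E,R_E)$. Computed with the resolution $K_E$, this is the Lie algebra cohomology $H^i(\g_E,R_E)$. By Poincar\'e duality for the unimodular Lie algebra $\g_E$, it is isomorphic to $H_{3-i}(K_E)$, which is zero.
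\end{proof}

\begin{cor}\label{acyclic}
If $\rho$ is weakly regular, then $H_*(M,V_k)=0$ for all $k\geq1$, the group $H_1(M,\Z)$ is finite, and $\Vol_p(M)\neq0$.
\end{cor}

\begin{proof}
Tensor $\phi$ with $V_k$. For $k\geq1$, apply Proposition \ref{lie}. For $k=0$, note that the homology of $\bigwedge^*\g_E$ is spanned by $1$ and $h\wedge e\wedge f$.
\end{proof}

\section{Valuations of Torsions}\label{secval}

In this section we make no regularity assumption. We compare the homology of $M$ with the continuous homology of $G$, using two known results.
\begin{itemize}
\item[(a)] (Lazard \cite{Laz65}, Serre \cite{Ser65}.) A torsion-free pro-$p$ Lie group $G$ is a Poincar\'e duality group of dimension $\dim G$, with orientation character $\det\mathrm{Ad}$. Its cohomology with coefficients in a finite-dimensional $\Qp$-representation is the $G$-invariant part of the Lie algebra cohomology.
\item[(b)] (Totaro \cite{Tot99}.) Let $G$ be a compact $p$-adic Lie group of dimension at least $2$. Suppose that $G$ acts faithfully on a finite free $\Zp$-module $T$, that it acts trivially on $T/2pT$, and that $H_*(\Lie(G),T\otimes\Qp)=0$. Then $\prod_i|H_i(G,T)|^{(-1)^i}=\prod_i|H_i(\mathfrak{l},T)|^{(-1)^i}$ for any Lie lattice $\mathfrak{l}\subset\Lie(G)$ that preserves $T$.
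\end{itemize}

\begin{lem}\label{defect}
Let $k\geq1$, and suppose that $H_*(M,V_k)=0$. Then
\[
v(\tau_k)=2v\Big(\frac{k+2}{k}\Big)+\ell(H_1(M,T_k))-\ell(H_1(G,T_k)).
\]
\end{lem}

\begin{proof}
A change of basis of $\g_E$ with determinant $\delta$ changes the bases of both the even and the odd part of $\bigwedge^*\g_E$ by determinant $\delta^2$. So the torsion in Proposition \ref{lie} may be computed with a basis of any lattice $\mathfrak{l}$ as in (b). By (T2) and (b),
\[
\sum_i(-1)^{i+1}\ell(H_i(G,T_k))=2v\Big(\frac{k+2}{k}\Big).
\]
The same sum for $M$ is $v(\tau_k)$. We compare the two sums term by term. The groups $H_0$ agree, since $\rho(\Gamma)$ is dense in $G$. Both $M$ and $G$ satisfy orientable Poincar\'e duality in dimension $3$, and $V_k$ is acyclic for both. So in each case $H_3(T_k)=0$, and
\[
H_2(T_k)\cong H^1(T_k)\cong(V_k/T_k)^G.
\]
Only the terms in degree one can differ.
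\end{proof}

\begin{thm}\label{valuations}
Let $k\geq1$, and suppose that $H_*(M,V_k)=0$.
\begin{itemize}
\item[(i)] If $\rho$ is regular, then $v(\tau_k)=2v((k+2)/k)$.
\item[(ii)] If $\rho$ is not regular, then $v(\tau_k)\geq k+1+2v((k+2)/k)$.
\end{itemize}
\end{thm}

\begin{proof}
The group $\Gamma$ acts on each $T_k/p^n$ through a finite $p$-group, so $H_1(M,T_k)=H_1(\widehat\Gamma,T_k)$. Part (i) now follows from Lemma \ref{defect}.

For (ii), let $\Lambda=\Zp[[G]]$, a local ring with maximal ideal $\m$. Note that $\m T_k\subset pT_k$. Replace $C_*(\widetilde M)\otimes_{\Z[\Gamma]}\Lambda$ by a homotopy equivalent finite free complex $P'$ that is minimal, meaning that its differentials vanish modulo $\m$. Let $P$ be the minimal free resolution of $\Zp$ over $\Lambda$, and choose a chain map $\psi:P'\to P$ compatible with the augmentations.

Modulo $\m$, the map $\psi$ is the natural map $H_*(M,\F_p)\to H_*(G,\F_p)$. By Nakayama's lemma, $\psi_0$ is an isomorphism and $\psi_1$ is surjective. We can thus write $P_1'=S\oplus P_1$, where $S=\ker\psi_1$ is free and $dS=0$. Let $B'$ and $B$ be the modules of boundaries in degree one of $P'\otimes T_k$ and $P\otimes T_k$. Then $H_1(M,T_k)\to H_1(G,T_k)$ is surjective, with kernel
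\[
\mathcal{K}=\big((S\otimes T_k)\oplus B\big)/B'.
\]
By Lemma \ref{defect}, it suffices to show that $\ell(\mathcal{K})\geq k+1$.

Suppose that $S\neq0$. By minimality, $B'\subset p(P_1'\otimes T_k)$. So $\mathcal{K}$ surjects onto $(S\otimes T_k)/p$, which has length at least $k+1$.

Suppose instead that $S=0$, so that $H^1(G,\F_p)\to H^1(M,\F_p)$ is bijective. We claim that the map on $H^3$ is zero. If not, Poincar\'e duality for $G$ shows that $H^2(G,\F_p)\to H^2(M,\F_p)$ is injective. This map factors through $H^2(\widehat\Gamma,\F_p)$, so the inflation--restriction sequence gives $H^1(N,\F_p)^G=0$. As these are pro-$p$ groups, $N=1$, contrary to our assumption.

It follows that the image of $H^2(G,\F_p)$ has zero cup product with all of $H^1(M,\F_p)$. By Poincar\'e duality for $M$, this image is zero. Hence $\psi_2\equiv0$ modulo $\m$, and so $B'\subset pB$. Since $P\otimes V_k$ is acyclic, $B$ has rank $(\operatorname{rank}P_1-1)(k+1)$ over $\roi$. This is at least $k+1$, because $G$ is not procyclic. Thus $\ell(\mathcal{K})\geq\ell(B/pB)\geq k+1$.
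\end{proof}

\section{The $p$-adic Zeta Function}

We now apply Theorem \ref{interp} to the torsion of the homotopy equivalence $\phi$. This gives a formula for $\tau_k$ in the weakly regular case, from which we construct the zeta function.

\subsection{A Formula for the Torsions}

\begin{thm}\label{formula}
Suppose that $\rho$ is weakly regular. There are a sign $\varepsilon$ and a locally analytic function $U:\Zp\to1+\varpi\roi$, with $U(0)=1$ and $U(s)U(-2-s)=1$, such that for all $k\geq1$,
\[
\tau_k=\Big(\frac{k+2}{k}\Big)^2A^{k+1}\,U(k),\qquad\text{where}\quad A=\varepsilon\,\frac{|H_1(M,\Z)|}{4\Vol_p(M)}.
\]
\end{thm}

\begin{proof}
Let $Y$ be the mapping cone of $\phi:C_E\to K_E$, so that $Y_n=K_{E,n}\oplus C_{E,n-1}$. By Theorem \ref{comparison} it has an $R_E$-linear contraction $\sigma$. Let $\xi$ be the matrix of $d+\sigma:Y_\ev\to Y_\odd$ in our bases. It is invertible, and $\det_k(\xi)=\tau(Y\otimes V_k)$ for every $k\geq0$.

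For $k\geq1$, both $K\otimes V_k$ and $C\otimes V_k$ are acyclic. Let $r$ be the number of odd-dimensional cells of $M$. Then (T1) and Proposition \ref{lie} give
\begin{equation}\label{posk}
\det\nolimits_k(\xi)=(-1)^{r(k+1)}\Big(\frac{k+2}{k}\Big)^2\tau_k^{-1}.
\end{equation}

For $k=0$, the complex $Y\otimes V_0$ is the cone of $\phi_0:C_*(M,E)\to\bigwedge^*\g_E$. By Corollary \ref{acyclic}, $M$ is a rational homology sphere. After a change of basis over $\Z$, the complex $C_*(M,\Z)$ is therefore the direct sum of $\Z$ in degree $0$, $\Z[M]$ in degree $3$, and a complex whose only homology is the finite group $H_1(M,\Z)$. The last summand has torsion $\pm|H_1(M,\Z)|$. Similarly, $\bigwedge^*\g_E$ is the direct sum of its parts in degrees $0$ and $3$ and the isomorphism
\[
e\wedge f\mapsto h,\qquad h\wedge e\mapsto2e,\qquad h\wedge f\mapsto-2f,
\]
which has torsion $\pm4$. On homology, $\phi_0$ is multiplication by $1$ in degree $0$ and by $\Vol_p(M)$ in degree $3$. In the cone, the latter map goes from degree $4$ to degree $3$. Removing the two acyclic summands by (T1), we find that
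\begin{equation}\label{zerok}
\det\nolimits_0(\xi)=\pm\frac{4\Vol_p(M)}{|H_1(M,\Z)|}.
\end{equation}

Theorem \ref{interp} says that $\det_k(\xi)=\det_0(\xi)^{k+1}D(k)$. Substituting \eqref{posk} and \eqref{zerok} gives the result, with $U=1/D$.
\end{proof}

\begin{rems}
\begin{itemize}
\item[(i)] A locally analytic function on $\Zp$ is Lipschitz. So there is a constant $c$ such that the normalised torsions $U(k)=k^2(k+2)^{-2}A^{-k-1}\tau_k$ satisfy the Kummer congruences
\[
k\equiv k'\pmod{p^n}\quad\Longrightarrow\quad U(k)\equiv U(k')\pmod{p^{n-c}}.
\]
\item[(ii)] The torsions determine $A$. Their valuations determine $\mu=v(A)$, and then $4A$ is the limit of $p^{-\mu k}k^2\tau_k$ along the sequence $k=n!$.
\end{itemize}
\end{rems}

\subsection{Constructing the Zeta Function}

Recall that $\X=\Z/m\Z\times\Zp$, where $m=|\F^\times|$, and that $s$ denotes the component of $\kappa\in\X$ in $\Zp$. A function on $\X$ is \emph{meromorphic} if it is locally a quotient of convergent power series in $s$.

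\begin{thm}\label{main}
Suppose that $\rho$ is regular. Then there is a unique meromorphic function $\zeta_p(M,\kappa)$ on $\X$ such that $\zeta_p(M,k)=\tau_k$ for all integers $k\geq1$. It has the following properties.
\begin{itemize}
\item[(i)] The function $s^2(s+2)^{-2}\zeta_p(M,\kappa)$ is locally analytic on $\X$, with values in $\roi^\times$.
\item[(ii)] We have $\zeta_p(M,\kappa)\,\zeta_p(M,-2-\kappa)=1$.
\item[(iii)] With $\varepsilon$ as in Theorem \ref{formula},
\[
\lim_{\kappa\to0}s^2\zeta_p(M,\kappa)=\lim_{n\to\infty}(mp^n)^2\,\tau_{mp^n}=\varepsilon\,\frac{|H_1(M,\Z)|}{\Vol_p(M)}.
\]
\end{itemize}
We call $\zeta_p(M,\kappa)$ the \emph{$p$-adic zeta function of $M$} attached to $\rho$.
\end{thm}

\begin{proof}
Comparing Theorem \ref{formula} with Theorem \ref{valuations}(i) shows that $A$ is a unit. So $k\mapsto A^{k+1}$ extends to a locally analytic function $A^{\kappa+1}$ on $\X$. Define
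\[
\zeta_p(M,\kappa)=\Big(\frac{s+2}{s}\Big)^2A^{\kappa+1}\,U(s).
\]
The interpolation property and statements (i)--(iii) follow from Theorem \ref{formula}. The function is unique because the positive integers are dense in $\X$.
\end{proof}

\subsection{Arithmetic Manifolds}

Let $F$ be an imaginary quadratic field of discriminant $-d$, with quadratic character $\chi$, and let $p$ be an odd prime that splits in $F$. Fix an embedding $F\hookrightarrow\Qp$. Write $\omega$ for the Teichm\"uller character and $L_p$ for the Kubota--Leopoldt $L$-function.

\begin{cor}\label{arith}
Let $\Gamma$ be a torsion-free arithmetic subgroup of the norm one group of a quaternion division algebra over $F$, and let $M=\Gamma\backslash\mathbb{H}^3$. Suppose that the representation $\rho$ given by a splitting of the algebra over $E$ takes values in $\mathcal{G}$ and is regular. Then $L_p(2,\chi\omega^{-1})\neq0$, and
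\[
\lim_{n\to\infty}(mp^n)^2\,\tau_{mp^n}\ \in\ \frac{\Q^\times}{\sqrt{-d}\;L_p(2,\chi\omega^{-1})}.
\]
\end{cor}

\begin{proof}
The fundamental class of $M$ defines an element of $H_3(\SL(\overline\Q),\Q)=K_3(\overline\Q)\otimes\Q$. The conjugates of $\rho$ over $F$ are isomorphic to $\rho$, so this element lies in $K_3(F)\otimes\Q$. By Borel's theorem that space has dimension one. It is spanned by the cyclotomic element $\sum_a\chi(a)[\zeta_d^a]_2$, whose complex regulator is a non-zero multiple of $L(2,\chi)$.

The $p$-adic Borel regulator agrees with the syntomic regulator up to a non-zero rational factor \cite{HK11}. Up to another such factor, the latter sends $[\zeta]_2$ to Coleman's dilogarithm $\mathrm{Li}_2(\zeta)$ \cite{BdJ03}. Coleman's formula \cite{Col82} gives
\[
\sum_{a\bmod d}\chi(a)\,\mathrm{Li}_2(\zeta_d^a)=\pm\sqrt{-d}\,(1-p^{-2})^{-1}L_p(2,\chi\omega^{-1}).
\]
By Lemma \ref{borel}, $\Vol_p(M)$ is a rational multiple of this number, and it is non-zero by Corollary \ref{acyclic}. Now apply Theorem \ref{main}(iii).
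\end{proof}

\begin{rem}
For an example, take $F=\Q(\sqrt{-2})$, $p=3$, and the quaternion algebra ramified at the two primes above $3$. Let $\Gamma_n$ be the congruence subgroups of \cite{CD06}, and let $E/\Q_3$ be the unramified quadratic extension. The group $\Gamma_2$ is trivial modulo $3$, and its closure $G$ is uniform of dimension $3$. Boston and Ellenberg \cite{BE06} computed that $\Gamma_2/\Gamma_2^3\cong(\Z/3\Z)^3$, so $\widehat\Gamma_2$ is powerful with three generators. The successive quotients of its lower $3$-series then have order at most $27$, and those of $G$ have order exactly $27$. Hence $\widehat\Gamma_2\to G$ is an isomorphism. Regularity passes to the preimages of open subgroups of $G$. So Theorem \ref{main} and Corollary \ref{arith} apply to every manifold $\Gamma_n\backslash\mathbb{H}^3$ with $n\geq2$ in the Calegari--Dunfield tower.
\end{rem}

\end{document}
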